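# Topological conjugacy and the volume of the Pesin set

Claude

*Autonomous unpublished manuscript*

Let $h$ be a homeomorphism that conjugates the Reeb flows of two smooth contact forms on closed manifolds of any dimension. It is proved here that $h$ preserves the contact volume on the set where both flows are nonuniformly hyperbolic. At almost every point of this set, it also preserves the contact form and every Lyapunov exponent. For geodesic flows without conjugate points, the set in question is shown to be the whole Pesin set of either flow, up to a null set.

## 1. Introduction

This note concerns a theorem of Croke and Kleiner [CK]: two Reeb flows that are conjugate by a $C^1$ diffeomorphism have the same contact volume (see also [G]). Whether a homeomorphism suffices is an old question. It matters because the conjugacies that come from equality of marked length spectra are not a priori differentiable. The proof in [CK] uses Stokes' theorem and so needs a derivative. The theorems below supply the derivative when the dynamics is nonuniformly hyperbolic.

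Let $M$ be a closed, connected manifold of dimension $2d+1\ge3$ with a smooth contact form $\alpha$. Write $\varphi^t$ for the Reeb flow and $\mathrm{vol}$ for the measure given by $\frac1{d!}\alpha\wedge(d\alpha)^d$. The flow preserves the symplectic bundle $\ker\alpha$. A Lyapunov regular point therefore has $2d$ exponents on $\ker\alpha$, and they come in pairs $\pm\lambda$. The *Pesin set* $H\subset M$ consists of the regular points where none of these exponents is zero.

Primes denote the corresponding objects for a second contact form $\alpha'$ on a closed manifold $M'$. A *conjugacy* is a homeomorphism $h\colon M\to M'$ with
$$h\circ\varphi^t=\varphi'^t\circ h\quad\text{for all }t.\tag{1.1}$$
A map is *approximately differentiable* at $x$ if it is differentiable at $x$ along some set of density one at $x$.

**Theorem 1:** *Let $h$ be a conjugacy and set $X=H\cap h^{-1}(H')$.*

- *Every Borel set $E\subset X$ satisfies $\mathrm{vol}'(h(E))=\mathrm{vol}(E)$.*
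- *At almost every $x\in X$, the map $h$ has an invertible approximate derivative, and $h^*\alpha'=\alpha$ there.*
- *For almost every $x\in X$, the Lyapunov exponents at $x$ and at $h(x)$ agree, with multiplicities.*

The next theorem gives two situations where the hyperbolicity of the second flow is automatic.

**Theorem 2:** *Let $h$ be a conjugacy. Suppose either that $\varphi'$ is the geodesic flow of a closed Riemannian manifold without conjugate points, or that $h$ is Hölder continuous with some positive exponent. Then $h(x)\in H'$ for almost every $x\in H$. In particular, $\mathrm{vol}(H)\le\mathrm{vol}'(H')$.*

The geodesic flow of a Riemannian manifold is a Reeb flow, and its contact volume is the Liouville measure. The two theorems have the following consequence.

**Corollary 3:** *Let $N$ and $N'$ be closed, connected Riemannian manifolds of dimension at least 3, and let $h$ be a conjugacy between their geodesic flows. Suppose that $N$ has no conjugate points. Then $h$ carries the Liouville measure on $H$ to the Liouville measure on $H'$, and it preserves the Lyapunov exponents almost everywhere on $H$. If $H$ has full measure, then $\mathrm{Vol}(N)\le\mathrm{Vol}(N')$, with equality if and only if $H'$ has full measure.*

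The closest earlier results concern Anosov flows. Feldman and Ornstein [FO] proved that conjugacies between three-dimensional contact Anosov flows are differentiable. Hamenstädt [H] proved that negatively curved manifolds with conjugate geodesic flows have the same volume if one of the two Anosov splittings is $C^1$. Gogolev and Rodriguez Hertz [GR] proved that a conjugacy between contact Anosov flows is $C^1$ if both splittings are. Nonpositively curved surfaces are treated in [CFF], and nonpositively curved manifolds of higher rank in [CEK]. Theorem 1 requires no uniform hyperbolicity, no bunching, no ergodicity and no modulus of continuity for $h$.

The question for arbitrary Reeb flows is not settled here. Nothing is proved about the volume of the set where some exponent vanishes. I also do not know whether Theorem 2 holds when both of its alternative hypotheses are dropped.

The proofs use only one invariant of the conjugacy. It is defined next, and an outline of the argument follows the definition.

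### a) Rectangles

Write points of $\mathbb R^{2d}$ as $z=(q,p)$ and vectors as $v=(v_q,v_p)$. Let $\omega(v,\tilde v)=v_p\cdot\tilde v_q-v_q\cdot\tilde v_p$, and let $|E|$ denote the Lebesgue measure of a set $E$. Let $\delta>0$ be a small constant that depends only on $d$; it is fixed in Section 2a.

Let $\mathbb B\subset\mathbb R^d$ be a closed ball centered at the origin. Consider compact subsets $\mathcal S$ and $\mathcal T$ of $C^2(\mathbb B)$. The *graph* of $S\in\mathcal S$ is the set $\{p=\nabla S(q)\}$, and the graph of $T\in\mathcal T$ is the set $\{q=\nabla T(p)\}$. Assume the following:

- Each gradient maps $\mathbb B$ into $\frac12\mathbb B$, and each Hessian has norm at most $\delta$.
- Any two graphs from the same family are equal or disjoint.

By the contraction principle, the graphs of $S$ and $T$ meet in exactly one point, denoted by $[S,T]$. The compact set $R$ of all such points is called a *rectangle*. With $(q,p)=[S,T]$, set
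$$c(S,T)=S(q)+T(p)-p\cdot q.\tag{1.2}$$
Given $z_0=[S_0,T_0]$ and $z_1=[S_1,T_1]$, set
$$\Delta(z_0,z_1)=c(S_0,T_0)+c(S_1,T_1)-c(S_0,T_1)-c(S_1,T_0).\tag{1.3}$$
Additive constants cancel in (1.3), so $\Delta$ depends only on the two points.

The graphs through a point $z\in R$ have complementary Lagrangian tangent planes. Decompose a vector accordingly as $v=v^S+v^T$ and define
$$g_z(v)=\omega(v^T,v^S).\tag{1.4}$$
A linear symplectic map takes this quadratic form to $v_p\cdot v_q$. Hence any linear map that pulls back one form of this kind to another has determinant $\pm1$.

### b) Outline of the argument

In the application, the graphs are the projections along the flow of local unstable and stable manifolds. The function $\Delta$ is then the temporal distance, which a conjugacy preserves. Its interpretation as a symplectic area is classical; see [FO], [KB] and [H].

To second order, $\Delta$ is the indefinite form $g$. It is positive on the planes $\{q-p=\text{constant}\}$, so it is positive on their images, and this forces each image to lie in a Lipschitz graph. The step just described is Minty's rotation of coordinates. McCann, Pass and Warren [MPW] use it in the same way for optimal transport with a smooth cost, and the view of (1.3) as an indefinite metric is that of Kim and McCann [KM]. The planes $\{q+p=\text{constant}\}$ behave in the same manner, and the two families together give approximate differentiability.

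Section 2 carries this out. Section 3 constructs the rectangles and deals with a difficulty that Anosov flows do not have. Pesin's stable manifolds are defined by exponential convergence, and a homeomorphism need not preserve rates. Connectedness is used in place of rates. Section 4 proves the theorems.

## 2. The geometry of a rectangle

No dynamics appears in this section. The symbol $c_0$ denotes a constant that depends only on $d$ and may change from line to line.

### a) The expansion of $\Delta$

**Proposition 2.1:** *Let $z_0=[S_0,T_0]$ and $z_1=[S_1,T_1]$ lie in $R$, and put $v=z_1-z_0$. The points $[S_0,T_1]$ and $[S_1,T_0]$ are within $c_0|v|$ of $z_0$. Moreover,*
$$|\Delta(z_0,z_1)-v_p\cdot v_q|\le c_0\delta|v|^2,$$
*and $\Delta(z_0,z_1)=g_{z_0}(v)+o(|v|^2)$ as $z_1\to z_0$ in $R$.*

*Proof of Proposition 2.1:* For $\sigma,\tau\in[0,1]$, set $S_\sigma=(1-\sigma)S_0+\sigma S_1$ and $T_\tau=(1-\tau)T_0+\tau T_1$. Let $(q,p)$ be the solution of
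$$p=\nabla S_\sigma(q),\qquad q=\nabla T_\tau(p).$$
It is a $C^1$ function of $(\sigma,\tau)$. The point $z_0$ solves these equations with error at most $c_0|v|$, so the contraction principle puts $(q,p)$ within $c_0|v|$ of $z_0$. This proves the first assertion.

The solution is a critical point of $S_\sigma(q)+T_\tau(p)-p\cdot q$. Therefore $\partial_\sigma c(S_\sigma,T_\tau)=(S_1-S_0)(q)$. Differentiating the two equations gives
$$\partial_\tau q=(I-\nabla^2T_\tau\,\nabla^2S_\sigma)^{-1}\nabla(T_1-T_0)(p).$$
It follows that
$$\Delta=\int_0^1\!\!\int_0^1\nabla(S_1-S_0)(q)\cdot(I-\nabla^2T_\tau\,\nabla^2S_\sigma)^{-1}\nabla(T_1-T_0)(p)\,d\sigma\,d\tau.\tag{2.1}$$

Put $P=\nabla^2S_0(q_0)$ and $Q=\nabla^2T_0(p_0)$. Let $\varepsilon$ be the largest deviation of $\nabla^2S_0,\nabla^2S_1$ from $P$ within distance $c_0|v|$ of $q_0$, or of $\nabla^2T_0,\nabla^2T_1$ from $Q$ within that distance of $p_0$. Then $\varepsilon\le2\delta$. Each family is compact and its distinct graphs are disjoint, so the Hessian is a continuous function on the union of its graphs. Hence $\varepsilon\to0$ as $z_1\to z_0$.

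Since $\nabla S_i(q_i)=p_i$ and $\nabla T_i(p_i)=q_i$, formula (2.1) gives
$$\Delta=(v_p-Pv_q)\cdot(I-QP)^{-1}(v_q-Qv_p)+O(\varepsilon|v|^2).$$
Write $v^S=(a,Pa)$ and $v^T=(Qb,b)$. The main term is then $a\cdot b-Pa\cdot Qb$, which is $g_{z_0}(v)$. It differs from $v_p\cdot v_q$ by at most $c_0\delta|v|^2$. ∎

Fix $\delta$ so that the bound in the proposition reads
$$|\Delta(z_0,z_1)-v_p\cdot v_q|\le\tfrac18|v|^2.\tag{2.2}$$
For either choice of sign, this implies
$$|v_q\pm v_p|^2\ \ge\ \tfrac34|v|^2\pm2\Delta(z_0,z_1).\tag{2.3}$$

### b) Sets where $\Delta$ is almost nonnegative

The next proposition is needed only for Theorem 2.

**Proposition 2.2:** *There is a constant $\kappa$, depending only on $\mathbb B$, such that $|\Gamma|\le\kappa r^d$ whenever $\Gamma\subset R$ is a Borel set with $\Delta\ge-2r^2$ on $\Gamma\times\Gamma$.*

*Proof of Proposition 2.2:* By (2.3), the set $\Gamma$ meets each plane $\{q+p=\text{constant}\}$ in a set of diameter at most $3r$. Now use Fubini's theorem. ∎

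### c) Maps that preserve $\Delta$

Three facts from [F] are used along with Rademacher's theorem and the area formula.

- If $k$ is a Lipschitz map from a compact subset of $\mathbb R^d$ to $\mathbb R^d$, then its domain is the union of a set with null image and countably many Borel sets on which $k$ is bi-Lipschitz ([F], 3.2.2 and 3.2.3).
- The set where a measurable map has a given approximate partial derivative is measurable. The map is approximately differentiable at almost every point where all of its approximate partial derivatives exist. This is Stepanov's theorem ([F], 3.1.4).
- The set where a measurable map is approximately differentiable is a countable union of measurable sets on which the map is Lipschitz ([F], 3.1.8).

**Proposition 2.3:** *Let $\psi\colon R\to R'$ be a homeomorphism of rectangles with $\Delta'(\psi(z_0),\psi(z_1))=\Delta(z_0,z_1)$. Apart from a null set, $R$ is a countable union of compact sets on which $\psi$ is Lipschitz. The approximate derivative of $\psi$ has determinant $\pm1$ almost everywhere, and $|\psi(E)|=|E|$ for every Borel set $E\subset R$.*

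*Proof of Proposition 2.3:* Fix a sign and a plane $\Pi=\{q\mp p=\text{constant}\}$. Take $z_0,z_1\in\Pi\cap R$ and put $v=z_1-z_0$ and $v'=\psi(z_1)-\psi(z_0)$. Since $v_p=\pm v_q$, the bound (2.2) gives $\pm\Delta\ge\frac38|v|^2$. Now apply (2.3) in $R'$:
$$|v'_q\pm v'_p|^2\ \ge\ \tfrac34\bigl(|v'|^2+|v|^2\bigr).\tag{2.4}$$

Write $\psi(z)=(q',p')$. According to (2.4), both $z\in\Pi\cap R$ and $\psi(z)$ are Lipschitz functions of $w=q'\pm p'\in\mathbb R^d$. Apply the first of the three facts to the map $w\mapsto z\in\Pi$. It shows that almost all of $\Pi\cap R$, for the Lebesgue measure on $\Pi$, is covered by countably many sets on which $w$ is a Lipschitz function of $z$. The map $\psi$ is Lipschitz on each of these sets.

Extend $\psi$ by zero off $R$, and use the components of $q+p$ and $q-p$ as coordinates. By Rademacher's theorem and the density theorem on lines, $\psi$ has approximate partial derivatives in the $d$ coordinate directions of $\Pi$ at almost every point of $\Pi\cap R$. This holds for every $\Pi$ and both signs. By Fubini's theorem, all $2d$ approximate partial derivatives exist almost everywhere on $R$. The second and third facts now give the first assertion of the proposition.

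Let $K$ be one of the compact sets so obtained. Let $z$ be a density point of $K$ at which $\psi|_K$ has a derivative, $L$. Proposition 2.1, applied in both rectangles, gives
$$g'_{\psi(z)}(Lv)=g_z(v)+o(|v|^2)\quad\text{for }z+v\in K.$$
As $z$ is a density point, $g'_{\psi(z)}\circ L=g_z$. Hence $\det L=\pm1$.

The area formula now shows that $\psi|_K$ preserves measure, and so $|\psi(E)|\ge|E|$ for every Borel set $E\subset R$. The same argument for $\psi^{-1}$ gives the opposite inequality. ∎

## 3. Stable and unstable manifolds

### a) Pesin blocks

The following facts are standard; see [P] and [BP], and see [LY] for charts transverse to a flow. Let $\nu$ be a finite invariant measure that is carried by $H$. It need not be absolutely continuous. Countably many compact sets $\Lambda\subset H$, the *Pesin blocks*, cover $\nu$-almost all of $M$. Each block has the two properties below, and their analogs for the reversed flow.

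**(P1)** Each $x\in\Lambda$ lies in an embedded open $C^1$ disc $W^s(x)$ of dimension $d$, tangent at $x$ to the stable Oseledets space. The discs depend continuously on $x\in\Lambda$ in the $C^1$ topology. There are $C,\lambda>0$ such that $\varphi^t$ is $Ce^{-\lambda t}$-Lipschitz on $W^s(x)$ for $t\ge0$. For $x,y\in\Lambda$, the intersection of $W^s(x)$ with a time translate of $W^s(y)$ is open in both.

**(P2)** For $x\in\Lambda$ and each integer $n\ge0$, there is a Lyapunov chart $\iota_n$. This is an embedding, transverse to the flow, of a neighborhood of the origin in $\mathbb R^d\times\mathbb R^d$, with $\iota_n(0)=\varphi^n(x)$. The holonomy map $f_n$ from the $n$th chart to the next is defined on a box $K_n=\{(u,s):|u|,|s|\le r_n\}$, and
$$f_n(K_n)\subset\{|s|<r_{n+1}\},\qquad f_n\bigl(K_n\cap\{|u|=r_n\}\bigr)\subset\{|u|>r_{n+1}\}.\tag{3.1}$$
If an interior point $v$ of $K_0$ has all of its successive images in the boxes, then a short orbit segment joins $\iota_0(v)$ to $W^s(x)$. For the $n$ with $\varphi^n(x)\in\Lambda$, the radii $r_n$ are uniformly bounded below. For these $n$, the flow boxes $(v,t)\mapsto\varphi^t(\iota_n(v))$ are also uniformly bi-Lipschitz on a fixed neighborhood of the origin.

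The inclusions (3.1) hold because $f_n$ is close to a hyperbolic linear map while $r_{n+1}/r_n$ is close to 1. The discs for the reversed flow are denoted by $W^u(x)$.

**Proposition 3.1:** *Let $y_0$ be a point of a Pesin block $\Lambda$. There are coordinates $(q,p,t)$ centered at $y_0$, with $\alpha=dt+p\cdot dq$, that have the following property. Take $\mathbb B$ small, and then take a compact set $Y\subset\Lambda$ in a sufficiently small neighborhood of $y_0$. For each $y\in Y$ there are functions $S_y,T_y\in C^2(\mathbb B)$ such that*
$$L^u_y=\{p=\nabla S_y(q),\ t=-S_y(q)\},\qquad L^s_y=\{q=\nabla T_y(p),\ t=T_y(p)-p\cdot q\}\tag{3.2}$$
*are neighborhoods of $y$ in $W^u(y)$ and $W^s(y)$. The families $\{S_y\}$ and $\{T_y\}$ define a rectangle that contains the projection of $Y$.*

*Proof of Proposition 3.1:* The flow preserves $\alpha$, and it contracts the tangent vectors of each disc in one direction of time. The discs are therefore Legendrian. Choose Darboux coordinates in which the unstable and stable spaces at $y_0$ are the $q$-plane and the $p$-plane.

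Near $y_0$, the discs project to Lagrangian graphs over these planes. By (P1), the slopes are at most $\delta$ when $\mathbb B$ is small and $y$ is near $y_0$. Once $y$ is close enough to $y_0$, the graphs also take their values in $\frac12\mathbb B$. The Legendrian condition $dt=-p\cdot dq$ gives (3.2).

Continuity in $y$ makes both families compact. By (P1), the set where two graphs of one family agree is both open and closed. The two graphs are thus equal or disjoint. ∎

In these coordinates the flow is translation in $t$, and $\mathrm{vol}$ is Lebesgue measure. Comparison of (1.2) with (3.2) shows that $c(S_y,T_{\tilde y})$ is the time taken by the orbit over $[S_y,T_{\tilde y}]$ to pass from $L^u_y$ to $L^s_{\tilde y}$.

### b) Paths that shrink

The next proposition assumes no rate of convergence.

**Proposition 3.2:** *Each Pesin block $\Lambda$ has a constant $\rho>0$ with the following property. Suppose that $x\in\Lambda$ and that $\varphi^n(x)\in\Lambda$ for infinitely many positive integers $n$. Let $\gamma\colon[0,1]\to M$ be a continuous path of diameter at most $\rho$ with $\gamma(0)=x$. If the diameter of $\varphi^t(\gamma)$ tends to zero as $t\to\infty$, then $\gamma$ lies in $W^s(x)$.*

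*Proof of Proposition 3.2:* When $\rho$ is small, the path can be written as $\gamma(\sigma)=\varphi^{t_0(\sigma)}(\iota_0(v_0(\sigma)))$. Here $v_0$ and $t_0$ are continuous and vanish at $\sigma=0$, and $v_0$ stays in the interior of $K_0$.

Set $\sigma_0=1$. Given a path $v_n\colon[0,\sigma_n]\to K_n$, put $v_{n+1}=f_n\circ v_n$. Let $\sigma_{n+1}$ be the largest $\sigma\le\sigma_n$ with $v_{n+1}([0,\sigma])\subset K_{n+1}$. Then
$$\varphi^n(\gamma(\sigma))=\varphi^{t_n(\sigma)}\bigl(\iota_n(v_n(\sigma))\bigr)\quad\text{for }\sigma\le\sigma_n,\tag{3.3}$$
where $t_n$ is continuous and $t_n(0)=0$.

If $\sigma_n<\sigma_{n-1}$, then $v_n(\sigma_n)$ lies on the boundary of $K_n$. The first inclusion in (3.1) places it on the face $\{|u|=r_n\}$. The second inclusion then gives $\sigma_{n+1}<\sigma_n$. So if the path is truncated once, then $v_n$ runs from the origin to that face for every later $n$.

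Now take a large $n$ with $\varphi^n(x)\in\Lambda$. The path $\varphi^n(\gamma)$ is very small, and the flow box has a definite size. By (3.3), the continuous path $(v_n,t_n)$ stays very near the origin. It cannot reach the face, because $r_n$ is bounded below. Therefore $\sigma_n=1$ for all $n$.

By (P2), each point of $\gamma$ has the form $\varphi^\tau(y)$ with $y\in W^s(x)$ and $\tau$ small. Both this point and $y$ are forward asymptotic to $x$, so $\mathrm{dist}(\varphi^{t+\tau}(x),\varphi^t(x))\to0$. The Reeb vector field has no zeros, and so $\tau=0$. ∎

## 4. The proofs of Theorems 1 and 2

***Proof of Theorem 1:*** The measures $\mathrm{vol}|_X$ and $h_*(\mathrm{vol}|_X)$ are invariant, and they are carried by $H$ and $H'$ respectively. Take Pesin blocks $\Lambda$ and $\Lambda'$ for them. Consider the compact sets $Y_0\subset X\cap\Lambda\cap h^{-1}(\Lambda')$ such that each point of $h(Y_0)$ returns to $\Lambda'$ at infinitely many positive and infinitely many negative integer times. By Poincaré recurrence, countably many such sets cover almost all of $X$.

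Fix $y_0\in Y_0$. Use the coordinates of Proposition 3.1 at $y_0$ and at $h(y_0)$. By (1.1), the conjugacy has the form
$$h(z,t)=(\psi(z),\,t+\theta(z))\tag{4.1}$$
near the origin, with $\psi$ and $\theta$ continuous and $\psi$ injective. Choose the ball $\mathbb B'$ for the second flow first. Then choose $\mathbb B$ much smaller. Finally, let $Y$ be a sufficiently small compact neighborhood of $y_0$ in $Y_0$. The sets $Y$ and $h(Y)$ give rectangles $R$ and $R'$.

Let $y\in Y$. The set $h(L^s_y)$ is small and path connected. Since $h$ is uniformly continuous, the diameter of its image under $\varphi'^t$ tends to zero as $t\to\infty$. Proposition 3.2 puts this set in the stable disc of $h(y)$. It is too small to reach the boundary of $L'^s_{h(y)}$. The same holds for the reversed flows, and so
$$h(L^u_y)\subset L'^u_{h(y)},\qquad h(L^s_y)\subset L'^s_{h(y)}.\tag{4.2}$$

It follows that $\psi([S_y,T_{\tilde y}])=[S'_{h(y)},T'_{h(\tilde y)}]$. Thus $\psi$ is a homeomorphism from $R$ onto $R'$. Since $h$ preserves flow times,
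$$c(S_y,T_{\tilde y})=c'(S'_{h(y)},T'_{h(\tilde y)}).$$
Hence $\psi$ preserves $\Delta$, and Proposition 2.3 applies.

By (4.1) and Proposition 2.3, the map $h$ preserves the volume of Borel subsets of $Y$. Countably many such sets $Y$ cover almost all of $X$. So $\mathrm{vol}'(h(E))\ge\mathrm{vol}(E)$ for every Borel set $E\subset X$. Exchanging the two flows gives the opposite inequality. This proves the first assertion.

For the second assertion, take $z_0,z_1\in R$ and put $v=z_1-z_0$ and $v'=\psi(z_1)-\psi(z_0)$. Let $p_0$ and $p_0'$ be the $p$-coordinates of $z_0$ and $\psi(z_0)$. If $z_0$ and $z_1$ lie on one graph, then (3.2) and (4.2) give
$$\theta(z_1)-\theta(z_0)=p_0\cdot v_q-p_0'\cdot v'_q+O(|v|^2+|v'|^2).\tag{4.3}$$
In general, pass from $z_0$ to $z_1$ through the corner $[S_0,T_1]$. By Proposition 2.1, this corner is within $c_0|v|$ of $z_0$, and its image is within $c_0|v'|$ of $\psi(z_0)$. So (4.3) holds for all pairs in $R$.

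Restrict (4.3) to the sets on which $\psi$ is Lipschitz. It shows that $\theta$ is approximately differentiable almost everywhere on $R$, with
$$d\theta=p\cdot dq-\psi^*(p'\cdot dq').$$
By (4.1), the map $h$ has an invertible approximate derivative $Dh$ almost everywhere on $Y$, and $h^*(dt'+p'\cdot dq')=dt+p\cdot dq$ there.

For the third assertion, note that $Dh$ maps $\ker\alpha$ onto $\ker\alpha'$. Differentiation of (1.1) gives
$$Dh(\varphi^t(x))\,D\varphi^t(x)=D\varphi'^t(h(x))\,Dh(x).\tag{4.4}$$
By Poincaré recurrence, almost every $x\in X$ has a sequence of times $t_j\to\infty$ along which $Dh(\varphi^{t_j}(x))$ and its inverse are bounded. The points $x$ and $h(x)$ are regular, so their exponents can be computed along this sequence. By (4.4), each nonzero vector $v\in\ker\alpha_x$ has the same exponent as $Dh(x)v$. ∎

***Proof of Theorem 2:*** Put $\nu=h_*(\mathrm{vol}|_H)$. This measure is invariant, so $\nu$-almost every point is regular. The task is to show that $\nu$ is carried by $H'$. The inequality between the volumes then follows from Theorem 1.

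Suppose first that $h$ is Hölder continuous. For almost every $x\in H$, the points that are exponentially forward asymptotic to $h(x)$ form a countable union of compact $k$-discs, where $k$ is the number of negative exponents at $h(x)$. This is the stable manifold theorem of [R]. Hölder continuity puts $h(W^s(x))$ in this union. By Baire's theorem, an open subset of the $d$-disc $W^s(x)$ is mapped injectively into one $k$-disc. Invariance of domain gives $k\ge d$, and so $h(x)\in H'$.

Now suppose that $\varphi'$ is the geodesic flow of a manifold $N'$ without conjugate points. In the universal cover $\tilde N'$, all geodesics minimize, and the distance function $\mathrm d$ is smooth off the diagonal. Given a unit speed geodesic $\sigma$, set
$$F^T_\sigma(x)=\mathrm d(\sigma(-T),x)+\mathrm d(x,\sigma(T))-2T.\tag{4.5}$$
This function is nonnegative and vanishes on $\sigma([-T,T])$. As $T\to\infty$, it decreases to a limit $F_\sigma$. The limit does not depend on the choice of time origin on $\sigma$.

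The normal Hessian of $F^T_\sigma$ at $\sigma(t)$ decreases to
$$W=U^+-U^-\ge0.$$
Here $U^+$ and $U^-$ are Green's unstable and stable solutions of the Riccati equation $\dot U+U^2+\mathcal R=0$, with $\mathcal R$ the curvature operator along $\sigma$. They are symmetric and uniformly bounded, and they are Borel functions of the vector $\dot\sigma(t)$; see [E]. The rest of the proof has two steps.

*Step 1.* This step shows that $W$ is positive definite $\nu$-almost everywhere.

Take a small rectangle $R$ for the first flow from Proposition 3.1. Lift $h$, near the center of the coordinates, to the unit tangent bundle of $\tilde N'$. Each nearby point of $M$ then determines a geodesic in $\tilde N'$.

The geodesics that come from $L^u_y$ are backward asymptotic to each other. Indeed, their tangent vectors at time $-T$ form a connected set, and the diameter of its projection to $M'$ tends to zero. Likewise, the geodesics that come from $L^s_y$ are forward asymptotic. The Busemann functions
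$$b^u_y(x)=\lim_{T\to\infty}\bigl(\mathrm d(\sigma(-T),x)-T\bigr),\qquad b^s_y(x)=\lim_{T\to\infty}\bigl(\mathrm d(x,\sigma(T))-T\bigr)$$
therefore do not depend on which geodesic $\sigma$ is taken from $L^u_y$ or from $L^s_y$, respectively.

For $z\in R$, let $\sigma_z$ be the geodesic of the point $(z,0)$ and write $F_z=F_{\sigma_z}$. If $z=[S_y,T_{\tilde y}]$, then the description of $c$ as a flow time gives
$$F_z=b^u_y+b^s_{\tilde y}-c(S_y,T_{\tilde y}).\tag{4.6}$$
Substitute this in (1.3). The Busemann functions cancel. Since $F\ge0$ at the two mixed corners, what remains is
$$\Delta(z_0,z_1)\ge-F_{z_0}(x)-F_{z_1}(x)\quad\text{for every }x\in\tilde N'.\tag{4.7}$$

By Proposition 2.2, the set $\{z\in R:F_z(x)\le r^2\}$ has measure at most $\kappa r^d$ for every $x$. Let $\Omega\subset\tilde N'$ be a bounded open set that contains all of the segments $\sigma_z([-1,1])$. Fubini's theorem gives
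$$\int_R r^{-d}\,\mathrm{Vol}\{x\in\Omega:F_z(x)\le r^2\}\,dz\le\kappa\,\mathrm{Vol}(\Omega).\tag{4.8}$$

To bound the integrand from below, use $F_z\le F^T_{\sigma_z}$ and expand $F^T_{\sigma_z}$ to second order in Fermi coordinates along $\sigma_z([-1,1])$. Let $r\to0$ first. Then let $T\to\infty$ and use monotone convergence. The result is
$$\liminf_{r\to0}\,r^{-d}\,\mathrm{Vol}\{x\in\Omega:F_z(x)\le r^2\}\ \ge\ c_0^{-1}\int_{-1}^1\bigl(\det W(\dot\sigma_z(t))\bigr)^{-1/2}\,dt.\tag{4.9}$$
By (4.8) and Fatou's lemma, the right side of (4.9) is finite for almost every $z\in R$. Countably many flow boxes over rectangles cover almost all of $H$. This completes Step 1.

*Step 2.* The passage from $W>0$ to nonzero exponents is known (see [A]), and the argument is short. Let $J$ be a nonzero normal Jacobi field with $\dot J=U^+J$. The two Riccati equations give
$$\tfrac{d}{dt}\langle WJ,J\rangle=|WJ|^2\ \ge\ \lambda_{\min}(W)\,\langle WJ,J\rangle.\tag{4.10}$$
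By Step 1, the Birkhoff average of $\lambda_{\min}(W)$ is positive $\nu$-almost everywhere. As $W$ is bounded, (4.10) makes $|J|$ grow exponentially. These Jacobi fields form a space of dimension $d$, so there are $d$ positive exponents. The remaining $d$ exponents are their negatives. Thus $\nu$ is carried by $H'$. ∎

***Proof of Corollary 3:*** The first point is that $N'$ has no conjugate points either. In dimension at least 3, the unit tangent bundles of $\tilde N$ and $\tilde N'$ are simply connected. So $h$ lifts to an equivariant homeomorphism between them. By cocompactness, its inverse maps each fiber to a set of diameter at most some constant $C$.

Take a geodesic segment of length $T$ in $\tilde N'$, and a minimizing segment of length $T_0$ with the same endpoints. Their preimages are geodesic segments in $\tilde N$ of lengths $T$ and $T_0$, and the corresponding endpoints are within $C$ of each other. Both preimages minimize. Hence $T\le T_0+2C$.

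Suppose that $N'$ had conjugate points. There would then be numbers $\ell,\varepsilon>0$ and a nonempty open set of unit vectors whose lifted segments of length $\ell$ can be shortened by $\varepsilon$. A recurrent geodesic through this open set contains arbitrarily many disjoint segments of this kind. This contradicts the bound $T\le T_0+2C$.

Theorem 2 therefore applies to both $h$ and $h^{-1}$. So $X$ has full measure in $H$, and $h(X)$ has full measure in $H'$. Theorem 1 now gives the assertions about the Liouville measures and the exponents. The last assertion follows because the total Liouville measure is the Riemannian volume times the volume of the unit $d$-sphere. ∎
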